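\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Ss}{\mathrm{SS}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\title[Generic extensions and parabolic induction]{Generic extensions and subrepresentations of parabolic induction}
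\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Lapid and M\'inguez that the generic extension of two components of Lusztig's nilpotent variety in type $A$ gives a subrepresentation of the corresponding parabolic induction. Neither component is assumed to be rigid. The main step is to show that generic extensions commute with dilation of multisegments.
\end{abstract}

\maketitle

\section{Introduction}

Several questions on parabolic induction for $p$-adic general linear groups have been answered in terms of modules over a preprojective algebra, usually under a rigidity assumption. Examples are the irreducibility of $\pi\times\pi$ when $\pi$ comes from a rigid module, and the determination of the socle of $\pi\times\sigma$ for such $\pi$ \cite{LM1,LM2,Dr3}. In this paper we drop the rigidity assumption and describe an irreducible subrepresentation of $\pi\times\sigma$ for arbitrary irreducible $\pi$ and $\sigma$.

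We first fix the notation. Let $Q$ be the quiver with vertex set $\Z$ and arrows $i\to i+1$, and let $\Pi$ be its preprojective algebra over $\C$. Let $E_\alpha$ be the space of representations of $Q$ of dimension vector $\alpha$. The $\Pi$-modules of dimension vector $\alpha$ form Lusztig's variety $\Lambda_\alpha\subset T^*E_\alpha$. A \emph{component} is an irreducible component $C$ of some $\Lambda_\alpha$. It is the closure of the conormal bundle $C^\circ$ of an orbit $O_C\subset E_\alpha$, so components are indexed by multisegments. We write $A+B$ and $NA$ for the operations given by addition of multisegments. For a non-archimedean local field $\mathbb{F}$, Zelevinsky's classification \cite{Ze1} attaches to $C$ an irreducible representation $\pi_C$ of a general linear group over $\mathbb{F}$, with cuspidal support among the characters $|\cdot|^i$.

Let $A$ and $B$ be components. Write $\hom(B,A)$ for the generic value of $\dim\Hom_\Pi(Y,X)$ on pairs $(X,Y)\in A\times B$. Consider the exact sequences
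\[
0\to Y\to M\to X\to 0
\]
for which $\dim\Ext^1_\Pi(X,Y)$ is minimal. Aizenbud and Lapid \cite{AL} showed that the closure of the set of middle terms is a component, the \emph{generic extension} $A*B$. On the other side, let $o(\pi,\sigma)$ be the order of the pole at $s=0$ of the standard intertwining operator $\sigma\times\pi|\det|^s\to\pi|\det|^s\times\sigma$, and let $J_{\pi,\sigma}:\sigma\times\pi\to\pi\times\sigma$ be its leading coefficient.

\begin{theorem}\label{main}
For all components $A$ and $B$ there is an embedding
\[
\pi_{A*B}\hookrightarrow\pi_A\times\pi_B .
\]
More precisely, $o(\pi_A,\pi_B)=\hom(B,A)$, and $\pi_{A*B}$ is a direct summand of the image of $J_{\pi_A,\pi_B}$.
\end{theorem}

The embedding was conjectured by Lapid and M\'inguez \cite[Conjecture 5.1]{LM1}. They proved it when one component is rigid and its multisegment has no repeated segment \cite{LM1,LM2}. The formula for the pole was conjectured by Droschl \cite{Dr1}, who recently proved both statements when one component is rigid \cite{Dr3}. By the theory of types \cite{BK}, the embedding for any other cuspidal line follows from the case treated here.

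In the rigid case one can replace $\pi_A$ by a large power and cancel it afterwards. In general there is no such cancellation. We instead dilate both components, perturb them, and pass to a limit. This requires the following result, which concerns only $\Pi$-modules.

\begin{theorem}\label{dilation}
For all components $A,B$ and all positive integers $a,b,N$,
\[
\hom(bB,aA)=ab\hom(B,A),\qquad NA*NB=N(A*B).
\]
\end{theorem}

For general representations of a quiver without relations, the analogue of the first identity comes from the work of Schofield \cite{Sc} and Crawley-Boevey \cite{CB}. Fei has conjectured similar statements for quivers with potentials \cite{Fe1,Fe2}. Our proof is specific to type $A$. It uses the fact that the relevant quiver triangulates the plane, which lets us deform a brick one triangle at a time.

Section 2 collects the results we quote and introduces lattices of $\Pi$-modules. We study deformations of bricks in Section 3 and deduce Theorem \ref{dilation} in Section 4. Section 5 compares components through their Newton polytopes. We prove Theorem \ref{main} for a special class of pairs in Section 6, and for all pairs in Section 7.

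\section{Background}

\subsection{Intertwining operators and hyperbolic restriction}
Write $\IC_C$ for the intersection complex of $\overline{O_C}$. Its singular support $\Ss(\IC_C)$ is a union of components and contains $C$ \cite{Lu}. Let $A,B$ have dimension vectors $\alpha,\beta$, and put $\langle\alpha,\beta\rangle_Q=\sum\alpha_i\beta_i-\sum\alpha_i\beta_{i+1}$. Let $i:E^+\to E_{\alpha+\beta}$ be the inclusion of the representations preserving a fixed graded subspace of dimension vector $\beta$, and let $p:E^+\to E_\beta\times E_\alpha$ be the projection. Put $\Hyp=p_!i^*$. Denote by $m_j(C;A,B)$ the multiplicity of $\IC_B\boxtimes\IC_A$ in ${}^pH^{j-\langle\alpha,\beta\rangle_Q}(\Hyp\IC_C)$.

\begin{theorem}[{\cite[Theorems 4.1, 5.4, 5.5 and Corollary 4.3]{Dr2}; see also \cite[\S1, \S2.5]{Dr3}}]\label{droschl}
\leavevmode
\begin{enumerate}
\item The order $o(\pi_A,\pi_B)$ is the largest $j$ such that $m_j(C;A,B)\neq0$ for some $C$. The image of $J_{\pi_A,\pi_B}$ is semisimple, and for this $j$ it contains $\pi_C$ with multiplicity $m_j(C;A,B)$.
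\item We have $o(\pi_A,\pi_B)\le\hom(B,A)$. If equality holds, then $A*B\subset\Ss(\IC_C)$ for every $\pi_C$ in the image of $J_{\pi_A,\pi_B}$.
\end{enumerate}
\end{theorem}

We also use that $\pi_{A+B}$ is a subquotient of $\pi_A\times\pi_B$, and that every subquotient $\pi_C$ satisfies $O_{A+B}\subset\overline{O_C}$ \cite{Ze1,Ze2}.

\subsection{Lattices}
The following is an explicit version, in type $A$, of constructions in \cite{GLS,KR}. Renumber the vertices by $i\mapsto c-i$, so that the arrows of $Q$ lower the degree and the given components are supported in $\{1,\dots,n\}$. We fix $n$. A $\Pi$-module is now a graded $\C[x,y]$-module supported in $\{1,\dots,n\}$, where $\deg x=1$, $\deg y=-1$, and $y$ is the underlying representation of $Q$.

Grade $\C[x,y,z]$ by $\Z^2$, with
\[
\deg x=(1,0),\qquad\deg y=(-1,-1),\qquad\deg z=(0,1).
\]
Let $\cA$ be the category of graded modules $N=\bigoplus N_{i,k}$, with finite-dimensional pieces indexed by $1\le i\le n$ and $k\ge1$, such that $z:N_{i,k}\to N_{i,k+1}$ is bijective for $k\ge i$. The dimension vector of $N$ is $[N]=(\dim N_{i,k})_{k\le i}\in\Z^r$, where $r=n(n+1)/2$. We order $\Z^r$ componentwise and write $|d|$ for the sum of the coordinates of $d$.

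For $k\le i$, let $P_{i,k}$ be the module $\C[x,y,z]/(x^{n-i+1},y^k)$ generated in degree $(i,k)$. It lies in $\cA$ and represents the functor $N\mapsto N_{i,k}$. Hence $\cA$ is the module category of a finite-dimensional algebra defined over $\Q$.

The colimit along $z$ is an exact functor $N\mapsto N_\infty$ from $\cA$ to $\Pi$-modules. Its right adjoint $F$ is given by $(FX)_{i,k}=\ker(y^k|_{X_i})$. We call $N$ \emph{finite} if $N_\infty=0$. A \emph{lattice} of $X$ is a subobject $L\subset FX$ for which $V_L=FX/L$ is finite. An object $N$ is a lattice of $N_\infty$ exactly when $z$ is injective on it. Sums and intersections of lattices of $X$ are lattices of $X$.

\begin{lemma}\label{homological}
Let $N\in\cA$, let $V$ be finite, and let $L$ be a lattice.
\begin{enumerate}
\item $\cA$ has global dimension at most $3$, and $\Ext^j(V,N)\cong\Ext^{3-j}(N,V)^*$.
\item $\Hom(V,FX)=\Ext^1(V,FX)=0$, and $\Ext^j(FX,N)=0$ for $j\ge2$. If $N$ is generated in the degrees $(i,i)$, then also $\Ext^1(FX,N)=0$.
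\item $\Ext^3(L,N)=0$ and $\Ext^2(L,N)\cong\Hom(N,V_L)^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The higher terms of the Koszul resolution of $P_{i,k}$ are generated in degrees where every object of $\cA$ vanishes. So $\Ext$ in $\cA$ is the degree zero part of $\Ext$ over $\C[x,y,z]$. Since $\deg xyz=0$, (1) is local duality. A lattice has no submodule of finite length, so $\Ext^3(L,-)=0$.

The first claim in (2) follows from adjunction. The object $P_{i,i}$ is obtained by applying $F$ to a projective $\Pi$-module. As $\Pi$ is self-injective, $P_{i,i}$ is injective. The subobject $N'\subset N$ generated in the degrees $(i,i)$ is therefore a quotient of an injective, and $\Ext^2(FX,N')=0$. Since $N/N'$ is finite, $\Ext^2(FX,N/N')=0$ by duality. Thus $\Ext^2(FX,-)=0$, and then $\Ext^1(FX,N')=0$. Finally $\Ext^2(L,N)\cong\Ext^3(V_L,N)$, which gives (3).
\end{proof}

The Euler form $\langle-,-\rangle$ of $\cA$ is a nondegenerate form on $\Z^r$. We call a lattice \emph{unobstructed} if $\Ext^2(L,L)=0$, or equivalently if $\Hom(L,V_L)=0$.

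For a component $C$, put $d(C)=[FX]$ with $X\in C^\circ$. This vector determines $C$, and $d(A+B)=d(A)+d(B)$. We have $[FX]\ge d(C)$ whenever the $y$-part of $X$ lies in $\overline{O_C}$. Let $\Sigma(C)$ be the set of dimension vectors of lattices of a general module in $C$, and let $\cN(C)$ be its convex hull, the \emph{Newton polytope} of $C$. Having a lattice of a given dimension vector is a closed condition, so specializing to a direct sum gives
\begin{equation}\label{minkowski}
\cN(A+B)\subset\cN(A)+\cN(B).
\end{equation}

Let $X^*=\bigoplus X_i^*$, with $x$ and $y$ acting by the transposes of $y$ and $x$. This duality induces an involution $C\mapsto C^*$, and $\hom(B,A)=\hom(A^*,B^*)$. The formula $(L^\perp)_{i,k}=(L_{i,i-k})^\perp$ defines an order-reversing bijection from the lattices of $X$ to those of $X^*$. So $\cN(C^*)$ is the image of $\cN(C)$ under a fixed linear map. Also, the dimension vector of the smallest lattice of a general module in $C$ determines $d(C^*)$, and hence $C$.

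\subsection{Deformations and generic points}
Let $\Rep(d)$ be the scheme of objects of $\cA$ on a fixed graded space of dimension vector $d$. Its tangent space at $N$, modulo the tangent space of the orbit, is $\Ext^1(N,N)$, and it is smooth at $N$ if $\Ext^2(N,N)=0$. We need the two standard relative versions, for an exact sequence $0\to N'\to N\to N''\to0$.
\begin{enumerate}
\item[(D1)] If $\Ext^2(N,N')=0$, the scheme of such sequences is smooth over $\Rep([N''])$ at the given point.
\item[(D2)] If $\Ext^1(N',N'')=0$, the relative Grassmannian of subobjects is smooth over $\Rep([N])$ at $N'$, of relative dimension $\dim\Hom(N',N'')$.
\end{enumerate}

Components are defined over $\Q$. A point of a component, or of a product of components, is \emph{generic} if it lies in no proper closed subset defined over $\overline\Q$. Given a derivation $\partial$ of the field $\C$, base change along $c\mapsto c+\eps\,\partial c$ assigns to each module $N$ a class $\partial N\in\Ext^1(N,N)$. Since base change is an exact functor, these classes commute with morphisms and, up to sign, with extension classes.

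\begin{lemma}\label{derivation}
Let $(X_1,X_2)$ be a generic point of $C_1\times C_2$ and let $L_j$ be an unobstructed lattice of $X_j$. Every element of $\Ext^1(L_1,L_1)\oplus\Ext^1(L_2,L_2)$ has the form $(\partial L_1,\partial L_2)$.
\end{lemma}

\begin{proof}
A smooth neighborhood of $L_j$ in $\Rep([L_j])$ maps into $C_j$. So the given element yields a tangent vector to $C_1\times C_2$ at a generic point. This is a derivation of the function field with values in $\C$, and it extends to a derivation $\partial$ of $\C$. It remains to see that $\Ext^1(L,L)\to\Ext^1_\Pi(X,X)$ is injective for an unobstructed lattice $L$ of $X$. If $E$ is a self-extension of $L$ and $E_\infty$ splits, then $L\subset FX$ extends to a map $E\to FX$. This map has image in $L$ because $\Hom(L,V_L)=0$, so $E$ splits.
\end{proof}

\section{Deformations of bricks}

A \emph{brick} is a finite object $I\in\cA$ with $\End(I)=\C$. The goal of this section is Proposition \ref{dichotomy}.

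View finite objects as representations of the quiver with vertex set $\Z^2$ and arrows $x,y,z$. This quiver triangulates the plane, and each triangle $\Delta$ is an oriented cycle. Call $\Delta$ positive or negative according to the cyclic order of $x,y,z$. Each arrow $a:v\to w$ lies in one triangle of each sign. The commutation relations say that the two complementary paths from $w$ to $v$ act by the same map $a^*$. Write $N|_\Delta$ for the restriction of $N$ to a triangle, and $N|_a$ for the diagram $(a,a^*):N_v\rightleftarrows N_w$. If $xyz$ kills $N$, then $N|_a$ is a $2$-periodic complex. Define
\[
\begin{gathered}
\mathsf b:\bigoplus_a\Hom(I|_a,N|_a)\to\bigoplus_v\Hom(I_v,N_v),\\
(\mathsf bg)_v=\sum_{a\text{ leaving }v}g_{a,v}-\sum_{a\text{ entering }v}g_{a,v}.
\end{gathered}
\]

An extension of $I$ by $N$ is \emph{locally split} if it splits on each triangle. Take a copy of $(N\oplus I)|_\Delta$ on each triangle, and glue the positive copy to the negative one along $a$ by $1+g_a$. The six identifications around each vertex are consistent exactly when $\mathsf bg=0$. This gives a linear map from $\mathcal Z(I,N)=\ker\mathsf b$ to $\Ext^1(I,N)$. It is natural in $N$, and its image consists of the locally split extensions.

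\begin{lemma}\label{planar}
Let $I$ be a brick. Then $xyz$ kills $I$ and every self-extension of $I$. For $N=I$ the map $\mathsf b$ is surjective. It remains so on the subspace spanned by the identity maps and the null-homotopic endomorphisms of the complexes $I|_a$.
\end{lemma}

\begin{proof}
There is a vertex $v$ with $I_v\ne0$ and $I_{v+\deg x}=0$. The endomorphism $xyz$ of $I$ is a scalar and vanishes at $v$, so it is zero. On a self-extension, $xyz$ then factors through an endomorphism of $I$, which is zero for the same reason.

Let $(\psi_v)\in\bigoplus\End(I_v)$ be orthogonal, for the trace form, to the image of the stated subspace. Let $a:v\to w$ be an arrow and $h:I_w\to I_v$ a linear map. The pair $(ha,ah)$ is a null-homotopic endomorphism of $I|_a$, so $\tr(\psi_vha)=\tr(\psi_wah)$. As $h$ is arbitrary, $a\psi_v=\psi_wa$. Thus $\psi$ is an endomorphism of $I$, that is, a scalar $\lambda$. The identity of $I|_a$ gives $\lambda\dim I_v=\lambda\dim I_w$. Since $I$ has finite support, $\lambda=0$.
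\end{proof}

\begin{lemma}\label{gluing}
Let $N=I^{\oplus k}$ with $I$ a brick. For each triangle let $N_\Delta$ be a deformation of $N|_\Delta$ over $\C[[\eps]]$ on which paths of length three vanish. For each arrow let $u_a$ be an isomorphism between the two resulting deformations of $N|_a$, reducing to the identity. Assume that $k=1$ or that all $N_\Delta$ are constant. Then the $u_a$ can be modified so that the $N_\Delta$ glue to a deformation of $N$. If they already glue modulo $\eps^2$, the $u_a$ need not be changed modulo $\eps^2$.
\end{lemma}

\begin{proof}
Suppose that the product of the identifications around each vertex is $1$ modulo $\eps^m$. Composing $u_a$ with an automorphism $1+\eps^mg_a$ changes this product by $\eps^m\mathsf bg$ modulo $\eps^{m+1}$. Identity maps and null-homotopic maps lift to any deformation of a complex, and all endomorphisms lift to a constant one. By Lemma \ref{planar}, applied to each matrix entry if $k>1$, we can therefore pass from $m$ to $m+1$.
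\end{proof}

The deformation constructed in the next proof is the familiar smoothing of a crossing of curves, in the surface model of a gentle algebra.

\begin{proposition}\label{dichotomy}
For a brick $I$, at least one of the following holds.
\begin{enumerate}
\item $\Rep(k[I])$ is smooth at $I^{\oplus k}$ for every $k$.
\item $I$ has a deformation over $\C[[\eps]]$ on whose generic fiber some path has larger rank than on $I$.
\end{enumerate}
\end{proposition}

\begin{proof}
If all self-extensions of $I$ are locally split, the same is true for $I^{\oplus k}$. By Lemma \ref{gluing} every tangent vector at $I^{\oplus k}$ is then tangent to a formal arc, and (1) holds. Assume from now on that some self-extension is not locally split.

Representations of a triangle on which paths of length three vanish are modules over a self-injective Nakayama algebra. This algebra has six non-projective indecomposable modules. On the stable category they represent the six functors
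\[
H^0_a=\ker a/\im a^*,\qquad H^1_a=\ker a^*/\im a .
\]
The morphisms between them give a hexagon of maps $H^p_b\to H^{1-p}_a$, where $b$ follows $a$, in which consecutive maps compose to zero. By Yoneda's lemma, passing to the hexagon is fully faithful on the stable category. The shift interchanges $H^0$ and $H^1$. So connecting homomorphisms identify $\Ext^1$ with the parity-reversing morphisms of hexagons. Each non-projective indecomposable has a hexagon consisting of two one-dimensional spaces joined by an isomorphism.

Taken over all triangles, the spaces $H^p_a(I)$ form a module $H$ over a string algebra. Our self-extension gives a nonzero parity-reversing endomorphism $\zeta$ of $H$. By \cite{BR}, $H$ is a sum of string and band modules. No string occurs, since an end of a string would be a one-dimensional summand of some hexagon.

Let $\Gamma$ be the graph dual to the triangulation. A band follows a closed walk in $\Gamma$ without backtracking, and the parity $p$ alternates along the walk. The signs of the triangles also alternate. So we may orient the walk by requiring that it goes from positive to negative exactly on the edges where $p=0$. Now pull $H$ back to the universal cover of $\Gamma$, a tree on which the deck group $G$ acts freely. We obtain a direct sum of modules $H_\ell$, indexed by oriented lines $\ell$ in the tree and permuted by $G$.

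Choose a nonzero matrix component $H_\ell\to H_{\ell'}$ of $\zeta$. The lines $\ell$ and $\ell'$ have opposite orientations on the interval $S=\ell\cap\ell'$. Let $\zeta'$ be the sum of the components of $\zeta$ indexed by the $G$-orbit of $(\ell,\ell')$. It descends to a nonzero parity-reversing endomorphism of $H$.

We claim that, at a given vertex $\Delta$ of the tree, no line is both the source and the target of components of $\zeta'$ that are nonzero at $\Delta$. Otherwise we may assume that $\ell'=g\ell$ and $\Delta\in S\cap gS$ for some $g\ne1$. Both intervals lie in $\ell'$, and $g|_S$ is the restriction of a reflection of $\ell'$. Since $S$ meets its mirror image, it contains the center of the reflection. This point is fixed by $g$, a contradiction.

It follows that on each triangle $I|_\Delta=M'\oplus M''$, with $\zeta'$ given by a class in $\Ext^1(M',M'')$. Multiplying a cocycle for this class by $\eps$ defines a deformation $I_\Delta$. For an arrow $a$ of $\Delta$, split $M'|_a$ and $M''|_a$ into their cohomology and a contractible complex. We see that $I_\Delta|_a$ is the sum of a constant contractible complex and of $H_a$ with differential $\eps\zeta'_a$. So the two deformations of $I|_a$ are isomorphic, by a map whose reduction is the identity on cohomology. That reduction is homotopic to the identity, hence lifts to an automorphism, and we may assume that it is the identity. Lemma \ref{gluing} now gives a deformation of $I$. Where $\zeta'_a\ne0$, the rank of $a$ or of $a^*$ increases.
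\end{proof}

\section{Dilating generic extensions}

We begin with a formula for $\hom(B,A)$ of the kind proved for quivers in \cite{Sc,CB}. The closure argument at the end of its proof is a variant of the Wong sequences of \cite{IKQS}.

\begin{proposition}\label{optimal}
Let $(X,Y)$ be a generic point of $A\times B$, and let $K\subset FX$ be the largest subobject with $\Ext^1(FY,K)=0$. Then $K$ is an unobstructed lattice of $X$, and $\Hom(FY,V_K)=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{homological}, the objects $N$ with $\Ext^1(FY,N)=0$ form a torsion class, and it contains all objects generated in the degrees $(i,i)$. Since $K$ is the torsion part of $FX$, it is an unobstructed lattice, and $V=V_K$ is torsion-free.

Suppose that $\Hom(FY,V)\ne0$. Let $\iota:I\hookrightarrow V$ be minimal among the subobjects such that $V/I$ is torsion-free and $\Hom(FY,I)\neq0$. By minimality, every nonzero $\varphi:FY\to I$ has torsion cokernel. Since $I$ is torsion-free, $\psi\varphi\neq0$ for every nonzero $\psi\in\End(I)$. Considering eigenvalues on $\Hom(FY,I)$, we find that $I$ is a brick. Fix a nonzero $\varphi$.

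We claim that the map
\begin{equation}\label{transversal}
\mathcal Z(I,I)\to\Ext^1(FY,I)\oplus\Ext^1(I,V),\qquad g\mapsto(g\varphi,\iota g)
\end{equation}
is surjective. Let $K_1\subset FX$ be the preimage of $I$, and let $\eta\in\Ext^1(I,K)$ be its class. The connecting map embeds $\Ext^1(I,V)$ in $\Ext^2(I,K)$. For any derivation $\partial$, the class $\partial I$ is locally split, because each $I|_\Delta$ is isomorphic to a representation defined over $\Q$. Its image in $\Ext^1(FY,I)\oplus\Ext^2(I,K)$ is
\[
(\varphi\circ\partial(FY),\ \pm\,\partial K\circ\eta).
\]
By Lemma \ref{derivation}, the classes $\partial(FY)$ and $\partial K$ can be chosen freely. The map $\varphi_*:\Ext^1(FY,FY)\to\Ext^1(FY,I)$ has cokernel $\Ext^1(FY,I/\im\varphi)=0$. The cokernel of $\eta^*:\Ext^1(K,K)\to\Ext^2(I,K)$ embeds in $\Ext^2(K_1,K)\cong\Hom(K,V/I)^*=0$. This proves the claim.

Define a \emph{tower} of height $m$ to be a morphism $\iota_m:N_m\to V^m$ obtained as follows. In height one it is $\iota$. In height $m$ there is a locally split sequence $0\to N_{m-1}\to N_m\to I\to0$, and $\iota_m$ maps it to $0\to V^{m-1}\to V^m\to V\to0$, inducing a tower on the left and $\iota$ on the right. By Lemma \ref{planar} and the snake lemma, $\mathsf b$ is surjective for each $N_m$, and
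\[
0\to\mathcal Z(I,N_{m-1})\to\mathcal Z(I,N_m)\to\mathcal Z(I,I)\to0
\]
is exact. By induction from \eqref{transversal}, the map
\[
\mathcal Z(I,N_m)\to\Ext^1(FY,N_m)\oplus\Ext^1(I,V^m),\qquad g\mapsto(g\varphi,\iota_mg)
\]
is surjective. Given $c\in\Ext^1(FY,N_m)$, choose $g$ with image $(c,0)$, and let $N_{m+1}$ be the corresponding extension of $I$ by $N_m$. Then $c$ vanishes in $\Ext^1(FY,N_{m+1})$, and $\iota_m$ extends to $N_{m+1}$. Together with $N_{m+1}\to I\to V$, this extension is a tower of height $m+1$.

Let $V'\subset V$ be the sum of the images of all coordinates of all towers. By the last paragraph, each coordinate $N_m\to V'$ induces zero on $\Ext^1(FY,-)$. This functor is right exact, so $\Ext^1(FY,V')=0$. But $V'$ contains $I$ and $V$ is torsion-free, a contradiction.
\end{proof}

For any lattice $L$ of $X$ we have $\langle FY,L\rangle\le\dim\Hom(FY,L)\le\hom(B,A)$. Equality holds for $L=K$, and it forces $\Ext^1(FY,L)=0$. Therefore
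\begin{equation}\label{homformula}
\hom(B,A)=\max_{e\in\cN(A)}\langle d(B),e\rangle,
\end{equation}
and $K$ is the largest lattice at which the maximum is attained.

If $L$ is unobstructed, then $L^{\oplus m}$ is a smooth point of $\Rep(m[L])$. Let $\Omega_m(L)$ be the irreducible component containing it.

\begin{proposition}\label{lifting}
Let $L$ be an unobstructed lattice of a generic point $X$ of $C$. Then $N\mapsto N_\infty$ maps $\Omega_m(L)$ onto a dense subset of $mC$.
\end{proposition}

\begin{proof}
An object $N$ equals $F(N_\infty)$ exactly when $\Hom(S,N)=\Ext^1(S,N)=0$ for all finite simple $S$. This is an open condition, so the statement holds for $L=FX$. We use induction on $\dim V_L$.

Choose a maximal chain of torsion classes in $\cA$ containing the one generated by $L$. Let $\cT$ be the largest member for which the torsion part of $FX$ is $L$. Let $\cT'$ be the smallest member for which the torsion part is a larger lattice $L'$. These exist because a maximal chain is closed under unions and intersections. Since $\cT'$ covers $\cT$, the objects of $\cT'\cap\cT^\perp$ are the iterated extensions of a single object $I$ with $\End(I)=\C$ \cite[Theorem 3.3]{DIRRT}. In particular $N=L'/L$ is such an extension, and $I$ is a brick. The lattice $L'$ is unobstructed.

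We first exclude case (2) of Proposition \ref{dichotomy}. Let $I(\eps)$ be a deformation of $I$ over $\C[[\eps]]$. Embed $I$ in $N$ as the first step of a filtration with all quotients $I$, and let $L_1\subset L'$ be its preimage. Then $\Ext^2(L_1,L)\cong\Hom(L,V_L/I)^*=0$. By (D1) we obtain a deformation
\[
0\to L(\eps)\to L_1(\eps)\to I(\eps)\to0 .
\]
It gives a formal arc in $C$ through the generic point $X$, that is, an embedding of the function field of $C$ in $\C[[\eps]]$. Extend this to a ring homomorphism $\tau:\C\to\C[[\eps]]$ lifting the identity, and denote base change along $\tau$ by a superscript. The arc is then $X^\tau$. Since $\Hom(L,V_L)=0$, we have $L(\eps)=L^\tau$, so $I(\eps)\subset V_L^\tau$. Since $\Hom(I,V_{L'})=0$, in fact $I(\eps)\subset N^\tau$. Hence there is a nonzero map $I(\eps)\to I^\tau$. After division by a power of $\eps$ it is nonzero modulo $\eps$, and so it is an isomorphism. But all paths have the same rank on $I^\tau$ as on $I$.

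So case (1) holds. As $N^{\oplus m}$ degenerates to a direct sum of copies of $I$, it is a smooth point of $\Rep(m[N])$. Moreover $\Ext^2(L',L)\cong\Hom(L,V_{L'})^*=0$. By (D1), the scheme of exact sequences is smooth at
\[
0\to L^{\oplus m}\to L'^{\oplus m}\to N^{\oplus m}\to0 .
\]
For $m=1$, Lemma \ref{derivation} shows that every first-order deformation of the left term, or of the middle term, extends to the sequence. A first-order deformation of an $m$-fold sum is an $m\times m$ matrix of first-order deformations, so the same holds for all $m$. Thus the irreducible component through this sequence dominates both $\Omega_m(L)$ and $\Omega_m(L')$, up to isomorphism. The first two terms of any sequence in it are lattices of the same $\Pi$-module on a dense open set. The statement for $L$ now follows from the statement for $L'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dilation}]
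Let $X,Y,K$ be as in Proposition \ref{optimal}, so that
\begin{equation}\label{vanishing}
\Ext^1(FY,K)=0,\qquad\Ext^2(K,FY)=0,\qquad\Ext^2(K,K)=0 .
\end{equation}
The pairs $(K',Y')\in\Omega_a(K)\times(bB)^\circ$ such that $K'$ is a lattice and \eqref{vanishing} holds form an irreducible open set $U_{a,b}$ containing $(K^{\oplus a},Y^{\oplus b})$. On it
\[
\dim\Hom_\Pi(Y',K'_\infty)=\langle FY',K'\rangle=ab\hom(B,A).
\]
By Proposition \ref{lifting}, $U_{a,b}$ dominates $aA\times bB$. This proves the first identity.

Next we show that \eqref{vanishing} implies that every extension $0\to Y\to M\to X\to0$ comes from an extension
\[
0\to FY\to L\to K\to0 .
\]
Embed $Y$ in a projective-injective $\Pi$-module $D$. Then $L''=FD/FY$ is a lattice of $D/Y$, and $V_{L''}$ is the derived functor $R^1F(Y)$. Since $FD$ is projective,
\[
\Hom(K,R^1F(Y))^*\cong\Ext^2(L'',K)\cong\Ext^1(FY,K)=0 .
\]
So $K$ lies in the image of $FM\to FX$, and we take its preimage for $L$. By \eqref{vanishing} and Lemma \ref{homological}, $L$ is unobstructed.

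We may choose the data so that $M$ is isomorphic to a generic point of $A*B$. Over $U_{N,N}$, the cocycles defining extensions of $K'$ by $FY'$ form a vector bundle, because the higher $\Ext$ groups vanish. This irreducible family contains $L^{\oplus N}$, so it lies in $\Omega_N(L)$. By Proposition \ref{lifting}, the underlying $\Pi$-modules lie in $N(A*B)$. By the last paragraph they include all extensions for a general pair in $NA\times NB$. Hence $NA*NB=N(A*B)$.
\end{proof}

\section{Newton polytopes of components}

We will need to separate a component from the others in a singular support. The next statement is the analogue, for general modules, of the valuative independence of theta functions \cite{CMMM}.

\begin{proposition}\label{valuative}
Let $\theta$ be a rational linear form on $\Z^r$. If $\theta$ has a unique maximum point on $\cN(C)$ and on $\cN(C')$, and these points agree, then $C=C'$.
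\end{proposition}

\begin{proof}
Take general $X\in C$ and $X'\in C'$. For any rational $\theta$, the lattices of $X$ maximizing $\theta$ are closed under sums and intersections. Every finite quotient of a maximizing lattice has $\theta\ge0$. If $L$ is the largest one, every nonzero subobject of $V_L$ has $\theta<0$. In particular $L$ is unobstructed.

We claim that if the largest maximizing lattices $L,L'$ of $X,X'$ have the same dimension vector, then so do the smallest ones. The claim implies the proposition. Indeed, apply it to $\theta-s|\cdot|$ at each of the finitely many $s>0$ where a maximizing lattice changes. For large $s$ we find that the smallest lattices of $X$ and $X'$ have the same dimension vector, so $C=C'$.

To prove the claim, fix the dimension vector $e$ of a nonzero finite object with $\theta(e)=0$. It suffices to show that $L$ has a quotient of dimension vector $e$ if and only if $L'$ does. Choose a projective $P$ surjecting onto both. Let $\mathfrak M$ be the moduli space of pairs $(N,p:P\to N)$ with $[N]=e$, such that every subobject of $N$ has $\theta\le0$ and every proper subobject containing $\im p$ has $\theta<0$. These are the stable modules over a one-point extension algebra, for a small generic perturbation of $\theta$. So $\mathfrak M$ is projective and has a universal family \cite{Ki}.

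Let $S=\ker(P\to L)$, which has projective dimension at most one. For $(N,p)\in\mathfrak M$, all quotients of $N$ have $\theta\ge0$, so
\[
\Ext^1(S,N)\cong\Hom(N,V_L)^*=0 .
\]
Hence the spaces $\Hom(S,N)$ form a vector bundle $\cE$ on $\mathfrak M$ of rank $\rho=\langle S,e\rangle$. A projective resolution of $S$ shows that the class of $\cE$ in $K$-theory depends only on $[S]$. The restriction $p|_S$ is a section of $\cE$. At a zero of this section, $\im p$ is a quotient of $L$, so it has $\theta\ge0$ and equals $N$. Thus the zeros are exactly the quotients of $L$ of dimension vector $e$.

By (D2), the Grassmannian of $P$ is smooth at $S$, of dimension $\langle S,L\rangle$. Let $\Omega$ be a small irreducible open neighborhood of $S$. For $S_1\in\Omega$, the quotient $L_1=P/S_1$ is a lattice of a module in $C$ whose lattices have the set of dimension vectors $\Sigma(C)$. So $L_1$ is the largest maximizing lattice, and it has a quotient of dimension vector $e$ exactly when $L$ does.

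Fix $(N,p)$. The locus $\{S_1\in\Omega:S_1\subset\ker p\}$ has tangent space $\Hom(S_1,L_2)$, where $L_2=\ker p/S_1$. The lattice $L_2$ is maximizing, so $\Ext^1(S_1,L_2)\cong\Hom(L_2,V_{L_1})^*=0$. The locus therefore has dimension at most $\dim\Omega-\rho$. Consequently, for general $S_1$, the zero set of the section on each irreducible component $\mathfrak Y$ of $\mathfrak M$ is empty or of pure codimension $\rho$. It is nonempty exactly when $c_\rho(\cE)\cap[\mathfrak Y]$ has positive degree with respect to an ample class. This condition is the same for $L$ and $L'$.
\end{proof}

\begin{proposition}\label{containment}
If $C\subset\Ss(\IC_{C'})$, then $\cN(C')\subset\cN(C)$.
\end{proposition}

\begin{proof}
Fix the dimension vector $\alpha$ of $C$. A lattice $L$ of $X$ is a filtration by the submodules $\bigoplus_iL_{i,k}$. Refine its $k$-th layer by the vertices $n,n-1,\dots,k$, in this order. This identifies the lattices of dimension vector $d$ with the flags of submodules of a fixed type, in the sense of \cite{Lu}. Let $\mathcal L_d$ be Lusztig's complex for this type. Let $\mu_d(C)$ be the total multiplicity in $\mathcal L_d$ of the shifts of $\IC_C$. Put
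\[
b_C=\sum_d\mu_d(C)\,t^d,\qquad\phi_C=\sum_d\chi\bigl(\{L\text{ a lattice of }X:[L]=d\}\bigr)\,t^d,
\]
with $X\in C$ general. We use two results of Lusztig.

First, every module in $\Ss(\mathcal L_d)$ has a flag of the given type \cite[Theorem 13.3]{Lu}. So if $C\subset\Ss(\IC_{C'})$, the support of $b_{C'}$ lies in $\Sigma(C)$.

Second, the Euler characteristics of the varieties of flags in $X$ are the values of a linear form on the corresponding monomials of $U(\mathfrak n)$ \cite[\S12]{Lu}. The numbers $\mu_d(C)$ are the coordinates of these monomials in the canonical basis. So each $\phi_C$ is a linear combination of the $b_{C'}$.

Let $\theta$ be a rational linear form separating the finitely many $d$ that occur, and let $v(C)$ be its maximum point on $\cN(C)$. There is a unique lattice of dimension vector $v(C)$, so $\phi_C$ has leading term $t^{v(C)}$ with respect to $\theta$. By Proposition \ref{valuative}, the $v(C)$ are distinct. Hence the $\phi_C$ and the $b_C$ are two bases of one space. Since $b_C$ is supported in $\Sigma(C)$, the transition matrix is triangular when the components are ordered by $\theta(v(C))$. Its diagonal entries are nonzero, so $t^{v(C)}$ occurs in $b_C$. Varying $\theta$, we see that the support of $b_{C'}$ contains every vertex of $\cN(C')$.
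\end{proof}

Combining the two propositions with \eqref{homformula} and duality gives the following.

\begin{corollary}\label{monotone}
Suppose that $\cN(A')\subset\cN(A)$, as is the case when $A\subset\Ss(\IC_{A'})$. Then $\cN(A'^*)\subset\cN(A^*)$, and for every $B$,
\[
\hom(B,A')\le\hom(B,A),\qquad\hom(A',B)\le\hom(A,B).
\]
If the first inequality is an equality and $\langle d(B),-\rangle$ has a unique maximum point on $\cN(A)$, then $A'=A$.
\end{corollary}

\section{Pairs in general position}

Call a pair $(A,B)$ \emph{good} if $o(\pi_A,\pi_B)=\hom(B,A)$ and $\pi_{A*B}$ occurs in the image of $J_{\pi_A,\pi_B}$. By Theorem \ref{droschl}, our task is to show that all pairs are good. Here we do so under two extra conditions.

\begin{definition}
The pair $(A,B)$ is in \emph{general position} if
\begin{enumerate}
\item $\langle d(B),-\rangle$ has a unique maximum point on $\cN(A)$, and
\item $A=\sum A_i$, where the $d(A_i)$ span $\Q^r$ and $\hom(B,A)=\sum\hom(B,A_i)$.
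\end{enumerate}
\end{definition}

By Theorem \ref{dilation} and \eqref{minkowski}, this property passes from $(A,B)$ to $(aA,bB)$.

\begin{lemma}\label{strict}
Let $(A,B)$ be in general position. Suppose that $A\subset\Ss(\IC_{A'})$, $B\subset\Ss(\IC_{B'})$ and $\hom(B',A')\ge\hom(B,A)$. Then $(A',B')=(A,B)$.
\end{lemma}

\begin{proof}
By Corollary \ref{monotone}, $\hom(B,A')=\hom(B',A)=\hom(B,A)$, and $A'=A$. Let $A_c=\sum c_iA_i$ with $0\le c_i\le m$, and let $\bar A_c=\sum(m-c_i)A_i$. Since $\hom$ is subadditive and homogeneous,
\begin{align*}
m\hom(B',A)&\le\hom(B',A_c)+\hom(B',\bar A_c)\\
&\le\hom(B,A_c)+\hom(B,\bar A_c)\le m\hom(B,A).
\end{align*}
Hence $\hom(A_c^*,B'^*)=\hom(A_c^*,B^*)$ for all $c$. There are at least $m^r$ distinct vectors $d(A_c^*)$, all of size $O(m)$. So for large $m$ they do not all lie in a given finite union of hyperplanes. Choose $c$ such that $\langle d(A_c^*),-\rangle$ has a unique maximum point on $\cN(B^*)$. Corollary \ref{monotone} then gives $B'^*=B^*$.
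\end{proof}

For $X\in A$ and $Y\in B$, let $\bL(X,Y)$ be the vector space of off-diagonal blocks that make $Y\oplus X$ an extension of $X$ by $Y$. It is the kernel of the linearized preprojective relation, a map to $\bigoplus\Hom(X_i,Y_i)$ whose cokernel is dual to $\Hom_\Pi(Y,X)$. Our second condition is the following.
\begin{enumerate}
\item[$(*)$] For general $(X,Y)$, the extensions not lying in $(A*B)^\circ$ form a subset of codimension at least two in $\bL(X,Y)$.
\end{enumerate}

\begin{lemma}\label{nodivisor}
For any $A,B$, the pair $((N+1)A,NB)$ satisfies $(*)$ for all large $N$. Moreover $d((N+1)A*NB)\ge(N+1)\,d(A*B)-d(B)$.
\end{lemma}

\begin{proof}
Fix $y_1\in O_{aA}$ and $y_2\in O_{bB}$. The pairs $(X,Y)$ with these $y$-parts form a vector space. Over the open subset where $\dim\Hom_\Pi(Y,X)$ is minimal, the spaces $\bL(X,Y)$ form a vector bundle $\cE$. All its points lie in $aA*bB$, and those in $(aA*bB)^\circ$ form a dense open subset $\cE^\circ$.

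Put $G(a,b)=d(aA*bB)$, and suppose that $(a,b)=(a_1,b_1)+(a_2,b_2)$. By Theorem \ref{dilation}, $\cE$ contains a direct sum $M_1\oplus M_2$ of general extensions for the pairs $(a_jA,b_jB)$. So $G$ is subadditive. The same theorem gives $G(N,N)=NG(1,1)$. This proves the stated inequality. It also shows that $G(N+1,N)-NG(1,1)$ is nonincreasing and bounded below. Hence, for large $N$,
\[
G(N+1,N)=G(N,N-1)+G(1,1).
\]
Take $(a_1,b_1)=(N,N-1)$ and $(a_2,b_2)=(1,1)$. Then $M_1\oplus M_2\in\cE^\circ$.

The connected group $\mathrm{Aut}(y_1)\times\mathrm{Aut}(y_2)$ acts on $\cE$, and $\mathrm{Pic}(\cE)=0$. So an irreducible divisor in $\cE\setminus\cE^\circ$ is the zero set of a function $f$, which is semi-invariant by Rosenlicht's theorem on units. A character of this group is a product of powers of determinants on the multiplicity spaces of the segments. Therefore there are integers $\chi_A,\chi_B$ such that the scalars of the summands $a_jA$ and $b_jB$ act on $f$ with weights $a_j\chi_A$ and $b_j\chi_B$. The scalars of $M_j$ fix $M_1\oplus M_2$, and $f$ does not vanish there. Thus $a_j\chi_A+b_j\chi_B=0$ for $j=1,2$, and $\chi_A=\chi_B=0$.

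The scalars in $\mathrm{Aut}(y_1)$ rescale the fibers of $\cE$, so $f$ is constant on the fibers. Hence no divisor in $\cE\setminus\cE^\circ$ meets a general fiber, which proves $(*)$.
\end{proof}

The vanishing cycle computation below follows \cite[Lemma 4.2 and Proposition 4.1]{Dr3}. There the role of $(*)$ is played by an open orbit.

\begin{proposition}\label{special}
A pair in general position satisfying $(*)$ is good.
\end{proposition}

\begin{proof}
Put $Z=A*B$. Write $E_{\alpha+\beta}=E^0\oplus W_+\oplus W_-$, where $E^0=E_\beta\times E_\alpha$ and $E^+=E^0\oplus W_+$. In \cite[\S4.3]{Dr3}, Droschl constructs a Fourier--Sato transform along $W_-$ and a direct summand of $E^0$. It takes $\IC_Z$ to a perverse sheaf $\mathcal G$ on $\widehat E^0\times W$, where $W=W_+\oplus W_-^*$. The sheaf $\mathcal G$ is conic along $W$. If $q$ is the projection to $\widehat E^0$, then $q_!\mathcal G[\dim W_-]$ is the partial transform of $\Hyp\IC_Z$. The transforms are perverse exact and preserve singular supports, under the identifications
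\[
T^*(\widehat E^0\times W)=T^*E_{\alpha+\beta},\qquad T^*\widehat E^0=T^*E^0 .
\]
The covectors pulled back by $q$ correspond to the block upper triangular pairs $(x,y)$. The diagonal blocks give the point of $T^*\widehat E^0$, and the off-diagonal block gives the point of $W$.

Let $(Y,X)$ be a general point of $B\times A$, lying over $w\in\widehat E^0$. Choose a holomorphic function $f$ near $w$, with $f(w)=0$, such that the graph of $df$ meets $B\times A$ transversally at $(Y,X)$. Let $\Phi$ be the perverse sheaf of vanishing cycles of $\mathcal G$ along $fq$. Its support is the set of zeros of $fq$ at which $d(fq)\in\Ss(\mathcal G)$ \cite[Theorem 4.1]{Dr3}. Over a neighborhood of $w$, this set is $\{w\}\times\bL$ with $\bL=\bL(X,Y)$.

Let $\bL^\circ\subset\bL$ be the set of extensions in $Z^\circ$. Near such a point, $\Ss(\mathcal G)$ is the smooth Lagrangian $Z^\circ$. We check that it meets the graph of $d(fq)$ cleanly. The diagonal parts of the upper triangular tangent vectors to $Z^\circ$ form an isotropic subspace. This subspace contains the tangent space of $B\times A$, since the spaces $\bL(X',Y')$ for nearby pairs form a vector bundle contained in $Z$. So the two are equal. By transversality, a common tangent vector of $Z^\circ$ and the graph has zero diagonal part, and hence lies in $\bL$.

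The singular support of $\Phi$ lies in the normal cone of $\Ss(\mathcal G)$ along the graph \cite[\S\S6.4, 8.6]{KS}. For a clean intersection this cone is the conormal bundle of $\bL^\circ$. Put $l=\dim\bL$. Then $\Phi[-l]$ is a nonzero local system on $\bL^\circ$. By $(*)$, $\bL^\circ$ is simply connected, so $H^l_c(\bL^\circ,\Phi)\neq0$. By $(*)$ and perversity, $H^j_c(\bL\setminus\bL^\circ,\Phi)=0$ for $j\ge l-1$. Hence $H^l_c(\bL,\Phi)\ne0$.

On conic complexes $q_!$ is a hyperbolic restriction, so it commutes with vanishing cycles. It follows that $(Y,X)$ lies in the singular support of ${}^pH^l(q_!\mathcal G)$. By the description of $\bL$,
\[
l-\dim W_-=\hom(B,A)-\langle\alpha,\beta\rangle_Q .
\]
So there are $A',B'$ with $A\subset\Ss(\IC_{A'})$ and $B\subset\Ss(\IC_{B'})$, such that $m_j(Z;A',B')\ne0$ for $j=\hom(B,A)$. By Theorem \ref{droschl}, $j\le\hom(B',A')$. Lemma \ref{strict} gives $(A',B')=(A,B)$, and Theorem \ref{droschl} now shows that the pair is good.
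\end{proof}

\section{Arbitrary pairs}

It remains to pass from perturbed dilations of a pair back to the pair itself.

\begin{proposition}\label{descent}
Fix components $A,B,A',B'$, and put $A_N=NA+A'$, $B_N=NB+B'$ and $Z_N=A_N*B_N$. Suppose that
\[
\hom(B_N,A_N)\ge N^2\hom(B,A),\qquad|d(Z_N)|\ge N|d(A*B)|-O(1).
\]
If $(A_N,B_N)$ is good for all large $N$, then $(A,B)$ is good.
\end{proposition}

\begin{proof}
Put $\pi_0=\pi_{A'}$ and $\sigma_0=\pi_{B'}$, and put $\pi_i=\pi_A$ and $\sigma_i=\pi_B$ for $1\le i\le N$. Twist $\pi_i$ by $|\det|^{s_i}$ and $\sigma_j$ by $|\det|^{u_j}$, with formal parameters $s_i,u_j$. The standard operator
\[
\sigma_0\times\dots\times\sigma_N\times\pi_0\times\dots\times\pi_N\longrightarrow\pi_0\times\dots\times\pi_N\times\sigma_0\times\dots\times\sigma_N
\]
is a composite of operators that interchange one $\sigma_j$ with one $\pi_i$. Multiplying it by $\prod(s_i-u_j)^{o(\pi_i,\sigma_j)}$ gives an operator $\bJ$ without poles.

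Pass to Iwahori-fixed vectors. Then $\bJ$ is a map of free $\C[[s,u]]$-modules of finite rank. It commutes with the Iwahori--Hecke algebra completed at the common central character. This algebra is finite over a complete local ring. So it has an idempotent $e$ that kills a module of finite length exactly when $\pi_{Z_N}$ is not a subquotient of it.

Set all $s_i=s$ and all $u_j=0$. The representations $\pi_{A_N}$ and $\pi_{B_N}$ are subquotients of $\pi_0\times\dots\times\pi_N$ and $\sigma_0\times\dots\times\sigma_N$. By functoriality, $\bJ$ induces on their product the operator $s^k(J_{\pi_{A_N},\pi_{B_N}}+O(s))$, where
\[
0\le k=N^2\,o(\pi_A,\pi_B)+O(N)-\hom(B_N,A_N).
\]
Since $o(\pi_A,\pi_B)\le\hom(B,A)$, we conclude that $o(\pi_A,\pi_B)=\hom(B,A)$ and $k=O(N)$. As $(A_N,B_N)$ is good, some matrix entry of $e\bJ$ has a nonzero homogeneous part $h(s,u)$ of degree at most $k$.

A matching of size $m$ is a set of $m$ equations $s_i=u_j$, with $i,j\ge1$, in which no variable is repeated. Choose a matching of maximal size $m$ such that $h$ is nonzero on the subspace it defines. On that subspace, $h$ is divisible by $s_i-u_j$ for all unmatched $i,j\ge1$. Hence $(N-m)^2\le k$, and $N-m=O(\sqrt N)$.

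At the generic point of the subspace, the operator interchanging two factors is regular and invertible unless the factors are matched. Use these operators to make the matched factors adjacent in the source and in the target. By the braid and quadratic relations for intertwining operators, $\bJ$ becomes a nonzero multiple of the product of $m$ twists of $J_{\pi_A,\pi_B}$ and an identity map. Let $S$ be the image of $J_{\pi_A,\pi_B}$. Then the image of $\bJ$ is the generic fiber of a flat family with special fiber
\[
S^{\times m}\times(\pi_A\times\pi_B)^{\times(N-m)}\times\pi_{A'}\times\pi_{B'} .
\]
The idempotent $e$ is nonzero on the generic fiber, hence on the special fiber. So $\pi_{Z_N}$ is a subquotient of this product.

Choose $\pi_C$ in $S$ with $|d(C)|$ maximal. By the property of subquotients recalled after Theorem \ref{droschl},
\[
N|d(A*B)|-O(1)\le|d(Z_N)|\le N|d(C)|+O(\sqrt N).
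\]
Thus $|d(C)|\ge|d(A*B)|$. On the other hand $A*B\subset\Ss(\IC_C)$ by Theorem \ref{droschl}, so $O_{A*B}\subset\overline{O_C}$ and $d(C)\le d(A*B)$. Hence $C=A*B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Proposition \ref{descent} in three steps.

\emph{Step 1.} Let $(A,B)$ be in general position. By Lemma \ref{nodivisor} and Proposition \ref{special}, the pair $((N+1)A,NB)$ is good for large $N$. The inequalities required in Proposition \ref{descent} hold by Theorem \ref{dilation} and Lemma \ref{nodivisor}. So $(A,B)$ is good.

For the other two steps, let $\kappa(A)$ be the dimension vector of the lattice $K$ of Proposition \ref{optimal}. It is the unique point $e$ of $\cN(A)$ at which $(\langle d(B),e\rangle,|e|)$ is lexicographically maximal. It does not change when $B$ is dilated. Let $\rho(A,B)$ be the largest dimension of the span of the $d(A^i)$, over all decompositions $A=\sum A^i$ with $\kappa(A)=\sum\kappa(A^i)$. We use descending induction on $\rho(A,B)$.

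\emph{Step 2.} Suppose that $\rho(A,B)=r$. Let $P=\bigoplus P_{i,k}$. Then $P=F(P_\infty)$, so there is a component $T$ with $d(T)=[P]$. Put $B_N=NB+T$. We have
\[
\langle d(B_N),e\rangle=N\langle d(B),e\rangle+|e| .
\]
For large $N$, the unique maximum points of this form on $\cN(A)$ and $\cN(A^i)$ are $\kappa(A)$ and $\kappa(A^i)$. By \eqref{homformula}, $(A,B_N)$ is then in general position, and so is $(NA,B_N)$. The latter pair is good by Step 1.

Since $P$ is projective, (D2) shows that a general module of $B_N$ has a quotient $Y^0$ that is general in $NB$, with kernel of dimension independent of $N$. Hence $\hom(B_N,NA)\ge N^2\hom(B,A)$. Pushing out to $Y^0$, we see that a general module $M$ of $NA*B_N$ has a quotient $M^0$ in $NA*NB=N(A*B)$, again with kernel of bounded dimension. Therefore
\[
|[FM]|\ge|[FM^0]|-O(1)\ge N|d(A*B)|-O(1),
\]
and $(A,B)$ is good by Proposition \ref{descent}.

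\emph{Step 3.} Suppose that $\rho(A,B)<r$, and fix a decomposition $A=\sum A^i$ attaining $\rho(A,B)$. Consider the objects $P_{k,k}/x^mP_{k,k}$ with $1\le m\le n-k+1$. Each has the form $FX$ and is generated in degree $(k,k)$. Their dimension vectors span $\Q^r$, because $x^mP_{k,k}\cong P_{k+m,k}$ for $m\le n-k$. Choose one of them, $FX_R$ with $X_R\in R^\circ$, such that $d(R)$ is not in the span of the $d(A^i)$. Put $A_N=NA+R$.

By Lemma \ref{homological}, $\Ext^1(FX,FX_R)=0$ for all $X$. By (D2), a general module of $A_N$ therefore has a submodule $X^0$ that is general in $NA$. Restricting extensions to $X^0$ and using Theorem \ref{dilation} and Proposition \ref{optimal}, we obtain
\[
\begin{gathered}
\hom(B,A_N)\ge N\hom(B,A),\qquad d(A_N*NB)\ge N\,d(A*B),\\
\kappa(A_N)\ge\kappa(NA)=N\kappa(A).
\end{gathered}
\]
The last equality follows from \eqref{minkowski} and Proposition \ref{lifting}. By \eqref{minkowski}, the sequence of pairs of nonnegative integers
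\[
\bigl(\hom(B,A_N)-N\hom(B,A),\ |\kappa(A_N)|-N|\kappa(A)|\bigr)
\]
is lexicographically nonincreasing. So it is eventually constant, and then $\kappa(A_N)=\kappa(A_{N-1})+\kappa(A)$. The decomposition $A_N=A_{N-1}+\sum A^i$ shows that $\rho(A_N,NB)>\rho(A,B)$ for large $N$. By induction these pairs are good, and Proposition \ref{descent} completes the proof.
\end{proof}

We finish with a consequence for socles. Its hypothesis concerns only the representations, and rigidity of a component is not assumed.

\begin{corollary}
For all components $A$ and $B$, the representation $\pi_{B*A}$ is a quotient of $\pi_A\times\pi_B$. If $\pi_A\times\pi_A$ or $\pi_B\times\pi_B$ is irreducible, then the socle of $\pi_A\times\pi_B$ is $\pi_{A*B}$, and $\pi_A\times\pi_B$ is irreducible if and only if $A*B=B*A$.
\end{corollary}

\begin{proof}
The image of $J_{\pi_B,\pi_A}$ is a semisimple quotient of $\pi_A\times\pi_B$ containing $\pi_{B*A}$. Under the extra hypothesis, $\pi_A\times\pi_B$ and $\pi_B\times\pi_A$ have irreducible socles, and they are irreducible exactly when these socles are isomorphic \cite{KKKO}, \cite[Theorem 4.1]{LM1}. Theorem \ref{main} identifies the two socles.
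\end{proof}

\begin{thebibliography}{DIRRT}

\bibitem[AL]{AL} A. Aizenbud and E. Lapid, \emph{A binary operation on irreducible components of Lusztig's nilpotent varieties I: definition and properties}, arXiv:2103.12027.

\bibitem[BK]{BK} C. J. Bushnell and P. C. Kutzko, \emph{The admissible dual of $\mathrm{GL}(N)$ via compact open subgroups}, Ann. of Math. Studies 129, Princeton University Press, 1993.

\bibitem[BR]{BR} M. C. R. Butler and C. M. Ringel, \emph{Auslander--Reiten sequences with few middle terms and applications to string algebras}, Comm. Algebra \textbf{15} (1987), 145--179.

\bibitem[CB]{CB} W. Crawley-Boevey, \emph{On homomorphisms from a fixed representation to a general representation of a quiver}, Trans. Amer. Math. Soc. \textbf{348} (1996), 1909--1919.

\bibitem[CMMM]{CMMM} M.-W. Cheung, T. Magee, T. Mandel and G. Muller, \emph{Valuative independence and cluster theta reciprocity}, arXiv:2505.09585.

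\bibitem[DIRRT]{DIRRT} L. Demonet, O. Iyama, N. Reading, I. Reiten and H. Thomas, \emph{Lattice theory of torsion classes: beyond $\tau$-tilting theory}, Trans. Amer. Math. Soc. Ser. B \textbf{10} (2023), 542--612.

\bibitem[Dr1]{Dr1} J. Droschl, \emph{Poles of intertwining operators in terms of irreducible components of Lusztig's characteristic variety in type $A$}, arXiv:2508.13817.

\bibitem[Dr2]{Dr2} J. Droschl, \emph{Generalized Jantzen filtration, hyperbolic restriction, and characteristic cycles}, arXiv:2608.29312.

\bibitem[Dr3]{Dr3} J. Droschl, \emph{Socle formulas and pole orders in type A via vanishing cycles}, arXiv:2612.02107.

\bibitem[Fe1]{Fe1} J. Fei, \emph{Tropical $F$-polynomials and general presentations}, arXiv:1911.10513.

\bibitem[Fe2]{Fe2} J. Fei, \emph{On the general ranks of QP representations}, arXiv:2303.10591.

\bibitem[GLS]{GLS} C. Geiss, B. Leclerc and J. Schr\"oer, \emph{Generic bases for cluster algebras and the Chamber Ansatz}, J. Amer. Math. Soc. \textbf{25} (2012), 21--76.

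\bibitem[IKQS]{IKQS} G. Ivanyos, M. Karpinski, Y. Qiao and M. Santha, \emph{Generalized Wong sequences and their applications to Edmonds' problems}, J. Comput. System Sci. \textbf{81} (2015), 1373--1386.

\bibitem[Ki]{Ki} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

\bibitem[KKKO]{KKKO} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. \textbf{151} (2015), 377--396.

\bibitem[KR]{KR} B. Keller and I. Reiten, \emph{Cluster-tilted algebras are Gorenstein and stably Calabi--Yau}, Adv. Math. \textbf{211} (2007), 123--151.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[LM1]{LM1} E. Lapid and A. M\'inguez, \emph{A binary operation on irreducible components of Lusztig's nilpotent varieties II: applications and conjectures for representations of $\mathrm{GL}_n$ over a non-archimedean local field}, arXiv:2111.05162.

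\bibitem[LM2]{LM2} E. Lapid and A. M\'inguez, \emph{Socle formulas for rigid irreducible components of Lusztig's nilpotent varieties in type $A$}, arXiv:2610.26764.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{4} (1991), 365--421.

\bibitem[Sc]{Sc} A. Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. \textbf{65} (1992), 46--64.

\bibitem[Ze1]{Ze1} A. V. Zelevinsky, \emph{Induced representations of reductive $\mathfrak p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980), 165--210.

\bibitem[Ze2]{Ze2} A. V. Zelevinsky, \emph{The $p$-adic analogue of the Kazhdan--Lusztig conjecture}, Funct. Anal. Appl. \textbf{15} (1981), 83--92.

\end{thebibliography}

\end{document}
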